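# The sharp interface limit of Navier–Stokes/Cahn–Hilliard flow for the full range of mobilities ε³ ≪ m ≪ 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that weak solutions of the Navier–Stokes/Cahn–Hilliard system with interface width ε and mobility m converge to the classical two-phase flow with surface tension whenever ε³ ≪ m ≪ 1. The result holds for well-prepared data in two and three dimensions, with an algebraic rate, for as long as the classical flow is smooth. It covers model H, the Abels–Garcke–Grün model with unequal densities and viscosities, and the Stokes–Cahn–Hilliard system in domains and on surfaces. The condition on a constant mobility is also necessary: outside this range, convergence fails for every classical flow whose interfacial area is not constant.

## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d=2,3$, be a bounded smooth domain. We consider

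$$
\begin{gathered}
\partial_t(\rho(c)u)+\operatorname{div}(u\otimes j)-\operatorname{div}(2\nu(c)Du)+\nabla p=-\varepsilon\operatorname{div}(\nabla c\otimes\nabla c),\qquad \operatorname{div}u=0,\\
\partial_tc+\operatorname{div}(cu+J)=0,\qquad \mu=-\varepsilon\Delta c+\varepsilon^{-1}W'(c),\\
J=-m(c)\nabla\mu,\qquad j=\rho(c)u+\rho'J,
\end{gathered}\tag{1.1}
$$

with no-slip conditions for $u$ and homogeneous Neumann conditions for $c$ and $\mu$. Here $Du$ is the symmetric gradient. This is the model of Abels, Garcke and Grün [1]. It reduces to model H when $\rho$ is a positive constant, and to the Stokes–Cahn–Hilliard system when $\rho\equiv0$.

System (1.1) is widely used to compute the classical two-phase flow

$$
\begin{aligned}
\rho_\pm(\partial_tv+v\cdot\nabla v)-\operatorname{div}(2\nu_\pm Dv)+\nabla p=0,\quad \operatorname{div}v&=0&&\text{in }\Omega_t^\pm,\\
[v]=0,\quad V=v\cdot n,\quad [2\nu Dv-p\,\mathrm{Id}]\,n&=\sigma(\operatorname{div}_\Gamma n)\,n&&\text{on }\Gamma_t .
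\end{aligned}\tag{1.2}
$$

Here $\rho_\pm=\rho(\pm1)$ and $\nu_\pm=\nu(\pm1)$. The normal $n$ points into $\Omega_t^+$, $V$ is the normal velocity, and $[\cdot]$ is the value in $\Omega^+_t$ minus the value in $\Omega_t^-$.

Numerical analysis, such as that of Olshanskii and Shakipov [2], compares a scheme with the diffuse model. It leaves open whether the diffuse model approximates (1.2) as $\varepsilon\to0$, and how $m$ must be scaled. We answer both questions.

### Previous results

Write $m=\varepsilon^\alpha$.

* Convergence to (1.2) was derived formally in [1] for $\alpha=1$. Various exponents have been proposed on asymptotic and numerical grounds [3, 4, 5].
* Abels and Lengeler [6] proved that for $0\le\alpha<1$ a subsequence converges to a varifold solution. They obtain no rate and do not identify the limit with the classical solution. For $\alpha>3$ they constructed radial solutions, with inflow and outflow, whose limit violates the Young–Laplace law.
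* Abels and Marquardt [7] proved convergence with rates for $\alpha=0$, for the two-dimensional Stokes system with equal viscosities and for short times. Their limit is a Stokes/Mullins–Sekerka system.
* Convergence to (1.2) is known when the Cahn–Hilliard equation is replaced by the Allen–Cahn equation. Abels, Fischer and Moser [8] treat equal densities and viscosities. The paper [9] treats unequal viscosities for $d=2$ and $m\sim\sqrt\varepsilon$.

The 2026 overview in [10] remarks that the relative energy method does not seem to apply directly to Cahn–Hilliard systems. To our knowledge, convergence of (1.1) to the classical solution of (1.2) has not been proved for any scaling of the mobility.

### Assumptions

Let $I\supset[-1,1]$ be an open interval.

**(A1)** $W\in C^2(I)$, $W(\pm1)=0$, and $W(s)\ge a_0(|s|-1)^2$ on $I$ for some $a_0>0$.

**(A2)** $\nu$ is Lipschitz on $I$ and lies between two positive constants. The function $\rho$ is affine, and on $I$ it either lies between two positive constants or vanishes identically.

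These allow the quartic and the Flory–Huggins potentials. Set

$$q=\sqrt{2W}\,1_{[-1,1]},\qquad \psi(s)=\int_{-1}^sq,\qquad\sigma=\psi(1).$$

By (A1), $q$ is Lipschitz and comparable to $(1-|s|)_+$.

**(A3)** The mobility is a bounded, continuous, positive function, which may depend on $\varepsilon$. The numbers $m_\pm>0$ satisfy

$$m_-\,q(s)^2\le m(s)\le m_+\big(1+\sqrt{W(s)/\varepsilon}\big).$$

For a constant mobility one can take $m_+=m$ and $m_-=m/\max q^2$.

A **classical solution** of (1.2) on $[0,T]$ consists of smoothly evolving closed hypersurfaces $\Gamma_t\subset\Omega$ separating $\Omega_t^+$ from $\Omega_t^-$, and a pair $(v,p)$ that is smooth on the closure of each space-time phase, with $v=0$ on $\partial\Omega$. In particular $v$ is Lipschitz. Put $\chi=\pm1$ in $\Omega_t^\pm$.

Unmarked integrals are over $\Omega$, and $\|\cdot\|$ is the $L^2(\Omega)$ norm. Define

$$e=\frac\varepsilon2|\nabla c|^2+\frac{W(c)}\varepsilon,\qquad \mathcal E=\int\frac{\rho(c)}2|u|^2+e,\qquad \mathcal D=\int2\nu(c)|Du|^2+m(c)|\nabla\mu|^2 .$$

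A **weak solution** of (1.1) has $u\in L^2_tH^1_0$ solenoidal, $c\in L^\infty_tH^1\cap L^2_tH^2$ with values in $I$, and $\mu\in L^2_tH^1$. The equation for $\mu$ and the Neumann condition for $c$ hold a.e. For a.e. $t$ it satisfies

$$\Big[\int cg\Big]_0^t=\int_0^t\!\!\int c\,\partial_tg+(cu+J)\cdot\nabla g,\tag{1.3}$$

$$\Big[\int\rho(c) u\cdot\varphi\Big]_0^t=\int_0^t\!\!\int\rho(c) u\cdot\partial_t\varphi+u\cdot(j\cdot\nabla)\varphi-2\nu(c)Du:D\varphi+\varepsilon\nabla c\otimes\nabla c:\nabla\varphi,\tag{1.4}$$

$$\mathcal E(t)+\int_0^t\mathcal D\le\mathcal E(0).\tag{1.5}$$

Here $g,\varphi\in L^\infty_tW^{1,\infty}\cap H^1_tL^2$, and $\varphi$ is solenoidal and vanishes on $\partial\Omega$. By density this is equivalent to using smooth test functions. For existence of weak solutions see [11, 12], and for classical solutions see [13].

### Results

Let $z$ be the signed distance to $\Gamma_t$, positive in $\Omega_t^+$, and let $n=\nabla z$. Fix $\delta>0$ so small that, for all $t\in[0,T]$, the set $\{|z|\le2\delta\}$ is a tubular neighbourhood contained in $\Omega$. Put $N=\{|z|<\delta\}$.

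Choose $\zeta\in C_c^\infty(-\delta,\delta)$ with $\zeta(0)=1$ and $0\le\zeta(s)\le1-s^2/\delta^2$ on $(-\delta,\delta)$, and set $\xi=\zeta(z)n$. Let $\vartheta$ be smooth on $\overline\Omega\times[0,T]$, with $\vartheta=z$ in $N$ and $\chi\vartheta\ge\delta$ outside $N$. Following [14, 15, 8], define

$$e_\xi=e-\xi\cdot\nabla\psi(c),\qquad R=\psi(c)-\psi(\chi),$$

$$E_\Gamma=\int e_\xi+|\vartheta R|,\qquad E=\int\frac{\rho(c)}2|u-v|^2+E_\Gamma .$$

**Theorem 1 (convergence).** *Assume (A1)–(A3) and fix a classical solution on $[0,T]$. There are $C,\gamma>0$, depending only on $\Omega,W,\rho,\nu,T$ and this solution, with the following property. Every weak solution with*

$$\omega:=E(0)+\varepsilon+m_++\frac{\varepsilon^3}{m_-}\le1$$

*satisfies*

$$\operatorname*{ess\,sup}_{0<t<T}\big(E(t)+\|c(t)-\chi(t)\|^2\big)+\int_0^T\|\nabla(u-v)\|^2\,dt\le C\omega^\gamma.\tag{1.6}$$

The standard data are $u(0)=v(0)$ and $c(0)=c_*(\vartheta/\varepsilon)$, where $c_*'=q(c_*)$ and $c_*(0)=0$. They have $E(0)=O(\varepsilon^2)$, because $c_*$ converges exponentially to $\pm1$. Theorem 1 therefore gives an algebraic rate for $m=\varepsilon^\alpha$ and every $0<\alpha<3$. It also covers the regularized degenerate mobilities $(1-s^2)_++\varepsilon^k$, $k\ge1$, for which $m_-\sim1$ and $m_+\sim\sqrt\varepsilon$.

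**Theorem 2 (the range is exact).** *Assume (A1)–(A2), and suppose that the area $|\Gamma_t|$ is not constant on $[0,T]$. Consider a sequence of weak solutions with $\varepsilon\to0$, constant mobilities $m=m_\varepsilon>0$, and $E(0)\to0$. The following are equivalent.*

1. *$m\to0$ and $m/\varepsilon^3\to\infty$.*
2. *The left side of (1.6) tends to zero.*
3. *$(u,c)\to(v,\chi)$ in the sense of distributions on $\Omega\times(0,T)$.*

In particular, convergence to (1.2) fails at both endpoints $\alpha=0$ and $\alpha=3$.

**Theorem 3 (surfaces).** *Theorems 1 and 2 hold for the surface Stokes–Cahn–Hilliard model of [2, 16]. That is, $\Omega$ may be replaced by a smooth closed connected hypersurface in $\mathbb R^{d+1}$, with $\rho\equiv0$, constant $\nu$, and $u,v$ tangential and orthogonal to the Killing fields.*

Our exponent $\gamma$ deteriorates with $T$, and we do not claim that it is optimal. We do not identify the limits outside the range of Theorem 2, such as the Mullins–Sekerka limit for $m\sim1$.

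### Method

The derivative of $E$ contains an integral of the discrepancy

$$\mathfrak d=\frac\varepsilon2|\nabla c|^2-\frac{W(c)}\varepsilon .$$

As emphasized in [8], the direct bound for this integral is $\sqrt E$, which is too weak. We test the equation for $\mu$ with two nonlinear functions of $c$, corresponding to translation and dilation of the optimal profile. This bounds the integral by $E\log(1/E)$, up to errors that are small when $m\gg\varepsilon^3$ (Section 3).

The second ingredient is to replace $\psi(c)$ by an affine function of $c$ before differentiating in time. The Cahn–Hilliard flux is then tested only against smooth functions (Section 5).

Unequal viscosities require a corrector that moves the kink of $v$ to the actual interface. That idea, and the use of a logarithmic Gronwall argument with it, come from the weak–strong uniqueness theorem of Fischer and Hensel [17] for sharp interfaces. Our corrector is different: it is an explicit Newtonian potential, linear in $c-\chi$, and needs no height function (Section 4).

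## 2. Preliminaries

Constants in $\lesssim$ and $O(\cdot)$ depend only on the data listed in Theorem 1. Write $(\nabla v)_{ik}=\partial_kv_i$ and

$$D_t=\partial_t+v\cdot\nabla,\qquad\kappa=\operatorname{div}\xi,\qquad\eta=\xi\cdot(\nabla v)\xi .$$

On $\Gamma_t$ both traces of $\eta$ equal $-\operatorname{div}_\Gamma v$. Hence $\eta$ is Lipschitz, and $\frac d{dt}|\Gamma_t|=-\int_{\Gamma_t}\eta$.

Integration by parts in (1.2) gives $\partial_t\chi+\operatorname{div}(\chi v)=0$ and, for solenoidal $\varphi\in H_0^1$,

$$\int\rho(\chi)D_tv\cdot\varphi+2\nu(\chi)Dv:D\varphi=-\sigma\int_{\Gamma_t}\kappa\,n\cdot\varphi=\int\psi(\chi)\,\varphi\cdot\nabla\kappa.\tag{2.1}$$

Set

$$X=\sqrt\varepsilon\,\nabla c,\qquad b=q(c)/\sqrt\varepsilon,\qquad Y=X-b\xi .$$

Then $\nabla\psi(c)=bX$ and

$$e_\xi=\tfrac12|Y|^2+\big(W(c)/\varepsilon-\tfrac12b^2|\xi|^2\big).$$

The last bracket is at least $\frac12b^2(1-|\xi|^2)$, and $1-|\xi|^2$ is comparable to $\vartheta^2$. Therefore

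$$|Y|^2+b^2\vartheta^2\lesssim e_\xi,\qquad |X|^2+b^2+e_\xi\lesssim e,\qquad \mathfrak d=b\,\xi\cdot Y+O(e_\xi).\tag{2.2}$$

Since $\int e=\int e_\xi-\int\kappa\psi(c)$, the assumption $E(0)\le1$ and (1.5) give

$$\mathcal E(t)+E(t)+\int_0^T\mathcal D\lesssim1,\qquad \|q(c)\|+\big\||c|-1\big\|\lesssim\sqrt\varepsilon.\tag{2.3}$$

For a fixed Lipschitz function $g$ on $I$, the function $g-g(-1)-\frac{g(1)-g(-1)}\sigma\psi$ is Lipschitz and vanishes at $\pm1$. By (2.3),

$$\Big\|g(c)-g(\chi)-\frac{g(1)-g(-1)}\sigma R\Big\|\lesssim\sqrt\varepsilon.\tag{2.4}$$

In particular, setting

$$\hat c=\tfrac\sigma2(1+c),\qquad r=\hat c-\psi(c),\qquad\hat R=\tfrac\sigma2(c-\chi)=R+r,$$

we have $\|r\|\lesssim\sqrt\varepsilon$.

**Lemma 2.1.** *Almost everywhere,*

$$D_t\vartheta=O(|\vartheta|),\qquad \xi\cdot D_t\xi=O(\vartheta^2),\qquad D_t\xi+(\nabla v)^T\xi=\eta\xi+O(|\vartheta|).$$

*Proof.* It suffices to work in $N$. The function $g=D_tz$ is smooth on each side of $\Gamma_t$ and vanishes on $\Gamma_t$. Thus $g=O(|z|)$ and $\nabla g=(n\cdot\nabla g)n+O(|z|)$. Also $\nabla g=D_tn+(\nabla v)^Tn$ and $n\cdot D_tn=0$. Hence

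$$D_tn+(\nabla v)^Tn=(n\cdot(\nabla v)n)\,n+O(|z|).$$

Now use $D_t\xi=\zeta'(z)g\,n+\zeta(z)D_tn$ and $\zeta'(z)=O(|z|)$. ∎

The statements in the rest of Sections 2–4 hold at a.e. fixed time. Define

$$f=\sqrt{e\,e_\xi}+|R| .$$

By (2.2), $b|Y|+b^2|\vartheta|\lesssim f$. For a function $g$ on $N$, its fibre integral is $\bar g(y)=\int_{-\delta}^\delta g(y+sn(y))\,ds$, $y\in\Gamma_t$.

**Lemma 2.2.** *We can write $f=f_1+f_2$ with $f_i\ge0$, $f_1=0$ outside $N$, $f_1\ge|R|$ in $N$, and*

$$\bar f_1\lesssim1,\qquad\|\bar f_1\|_{L^2(\Gamma_t)}^2+\|f_2\|_{L^1}\lesssim E_\Gamma .$$

*Moreover, for $g\in H^1(\Omega)$,*

$$\int|R||g|\lesssim\sqrt{E_\Gamma}\,\|g\|_{H^1}.\tag{2.5}$$

*Proof.* Integrating $\xi\cdot\nabla\psi(c)$ by parts along a fibre gives $\bar e\le\bar e_\xi+C$. The fibre integral of $\sqrt{e\,e_\xi}$ is therefore $O(\sqrt{\bar e_\xi})$ where $\bar e_\xi\le1$, and $O(\bar e_\xi)$ elsewhere.

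Since $|R|\le\sigma$, we have $\overline{|R|}\le2\sigma a+a^{-1}\overline{|zR|}$ for all $a>0$. Hence $(\overline{|R|})^2\lesssim\overline{|zR|}$.

In $N$, let $f_1=f$ on the fibres with $\bar e_\xi\le1$, and $f_1=|R|$ on the others. Outside $N$ we have $e=e_\xi$ and $|R|\lesssim|\vartheta R|$. The stated bounds follow.

For (2.5), use $\|\sup_{|s|<\delta}|g(y+sn)|\|_{L^2(\Gamma_t)}\lesssim\|g\|_{H^1}$ in $N$, and $\|R\|_{L^2(\Omega\setminus N)}^2\lesssim E_\Gamma$ outside. ∎

In Sections 3–5 we fix a time-independent number $\ell$ with

$$\omega^{1/5}\le\ell\le\tfrac13,\qquad\text{and put}\quad\Lambda=\log(1/\ell)\ge1 .$$

Thus $E(0)$, $\varepsilon$, $m_+$ and $\varepsilon^3/m_-$ are all at most $\ell^5$. No constant depends on $\ell$. By (A3) and (2.3), $\|m(c)\|\lesssim m_+$. Hölder's inequality and (A3) then give

$$\|J\|_{L^{4/3}}\lesssim\ell^{5/2}\sqrt{\mathcal D},\qquad\varepsilon^3\|q(c)\nabla\mu\|^2\le\ell^5\mathcal D.\tag{2.6}$$

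## 3. Equipartition of energy

**Proposition 3.1.** *We have*

$$\Big|\int\eta\,\mathfrak d\Big|\lesssim\Lambda\,(E_\Gamma+\ell+\ell\mathcal D).$$

*Proof.* **Step 1: an identity.** Let $P$ be continuous and piecewise $C^1$ on $[-1,1]$, and put $k=qP'$. Below, $q,q',P,k$ are evaluated at $c$ and set to zero where $|c|\ge1$. We claim that for $\phi\in H^1\cap L^\infty(\Omega)$,

$$\int\phi\,qP\mu=\int\phi\,k\,\mathfrak d+\int\phi\,(k+2q'P)\,e_\xi-\int\phi\,\kappa\,q^2P+\sqrt\varepsilon\int qP\,\nabla\phi\cdot Y.\tag{3.1}$$

The function $qP$ is Lipschitz on $\mathbb R$, so we may test the equation for $\mu$ with $\phi\,qP$. Since $W'q=2Wq'$ on $(-1,1)$, this gives

$$\int\phi\,qP\mu=\int\phi\,\big(k\,\varepsilon|\nabla c|^2+2q'Pe\big)+\varepsilon\int qP\,\nabla\phi\cdot\nabla c .$$

Now $\varepsilon|\nabla c|^2=\mathfrak d+e$, $e=e_\xi+q\,\xi\cdot\nabla c$, and $(k+2q'P)q=(q^2P)'$. The bracket therefore equals

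$$k\,\mathfrak d+(k+2q'P)e_\xi+\xi\cdot\nabla(q^2P).$$

Integrate the last term by parts and use $\varepsilon\nabla c-q\xi=\sqrt\varepsilon\,Y$. This proves (3.1).

**Step 2: large values of $\mu$.** Let $L=\ell^2/\varepsilon$. Apply (3.1) with $P\equiv1$ and $\phi=\max(-1,\min(1,\mu/L))$. Then $k=0$, $\phi\mu\ge(|\mu|-L)_+$ and $|\nabla\phi|\le|\nabla\mu|/L$. By (2.2), (2.3) and (2.6),

$$\int q\,(|\mu|-L)_+\lesssim E_\Gamma+\varepsilon+\varepsilon^{3/2}\ell^{-2}\|q\nabla\mu\|\sqrt{E_\Gamma}\lesssim E_\Gamma+\ell+\ell\mathcal D.\tag{3.2}$$

**Step 3: the transition layer.** Now take $P(s)=\int_0^sq^{-1}$ for $|s|\le1-\ell$. Extend $P$ affinely to the two remaining intervals so that $P(\pm1)=0$. Since $q$ is comparable to $1-|s|$,

$$|P|\lesssim\Lambda\min(1,q/\ell),\qquad|k|\lesssim\Lambda,\qquad k=1\ \text{ for }|s|<1-\ell .$$

Using $|\mu|\le(|\mu|-L)_++L$, (3.2) and $\int q^2\lesssim\varepsilon$, we get

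$$\int|qP\mu|\lesssim\Lambda\int q\,(|\mu|-L)_++\frac{\Lambda L}\ell\int q^2\lesssim\Lambda(E_\Gamma+\ell+\ell\mathcal D).$$

Apply (3.1) with $\phi=\eta$. Its last three terms are $O(\Lambda(E_\Gamma+\varepsilon))$. Hence $\int\eta\,k\,\mathfrak d$ obeys the asserted bound.

**Step 4: the tails.** Let $\iota$ be the indicator of $\{|s|\ge1-\ell\}$, and let $\Psi(s)=\int_0^s\iota q$. Then $|\Psi|\lesssim\ell^2$, and

$$\int\iota(c)\,e=\int\iota(c)\,e_\xi-\int\kappa\,\Psi(c)\lesssim E_\Gamma+\ell^2 .$$

Since $|(1-k)\mathfrak d|\lesssim\Lambda\,\iota(c)\,e$, the proposition follows. ∎

## 4. A corrector for unequal viscosities

If $\nu$ is constant, this section can be skipped by taking $w=0$ in Section 5.

In convolutions, functions on $\Omega$ are extended by zero. Put

$$K(x)=(|x|+\ell)^{1-d},\qquad h=1_N\big(\min(\Lambda,K*f)+\ell\big).$$

**Lemma 4.1.** *We have*

$$\int hf+\int h^2\lesssim\Lambda(E_\Gamma+\ell),\qquad\big\|K*|\hat R|\big\|^2\lesssim E_\Gamma+\ell .$$

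*Proof.* The projection $\pi:\overline N\to\Gamma_t$ is Lipschitz. So for $x\in\overline N$,

$$K*f_1(x)\lesssim\int_{\Gamma_t}K(\pi x-y)\,\bar f_1(y)\,dy,\qquad\int_{\Gamma_t}K(\pi x-y)\,dy\lesssim\Lambda .$$

Lemma 2.2 and Schur's test give

$$K*f_1\lesssim\Lambda,\qquad\int f_1\,(K*f_1)\lesssim\Lambda E_\Gamma .$$

The first bound extends to all $x$, because a nearest point $x'\in\overline N$ satisfies $|x'-y|\le2|x-y|$ for $y\in N$. As $K$ is even,

$$\int hf\le\Lambda\int f_2+\int(f_1+f_2)(K*f_1)+\ell\int f\lesssim\Lambda(E_\Gamma+\ell).$$

Next, for $d=2,3$ and $y,y'\in\Omega$,

$$\int_\Omega K(x-y)K(x-y')\,dx\lesssim|y-y'|^{3/2-d}.$$

The right side is integrable over the $(d-1)$-dimensional surface $\Gamma_t$. The same Schur argument thus gives $\|K*f_1\|^2\lesssim E_\Gamma$, with no logarithm.

Finally, $K$ is integrable on bounded sets, uniformly in $\ell$. The remaining claims follow from Young's inequality and

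$$h^2\lesssim(K*f_1)^2+\Lambda\,K*f_2+\ell^2,\qquad|\hat R|\le f_1+|R|1_{\Omega\setminus N}+|r| .\qquad∎$$

### The potential

Let $\phi_\ell$ be a standard mollifier at scale $\ell$. Let $G_\ell$ be its Newtonian potential, so that $\Delta G_\ell=\phi_\ell$. On bounded sets,

$$|G_\ell|+|\nabla G_\ell|+\ell\phi_\ell\lesssim K,\qquad|\nabla^2G_\ell|\lesssim(|x|+\ell)^{-d}.\tag{4.1}$$

For $i\le2$, convolution with $\nabla^iG_\ell$ is bounded on $L^2(\Omega)$ uniformly in $\ell$. For $i=2$ this follows from Plancherel's theorem. By (4.1) it also maps $L^1\to L^2$ and $L^2\to L^\infty$ with norm $O(\ell^{-3/2})$.

Fix a time-independent $\theta\in C_c^\infty(\Omega)$ that equals $1$ on $N$ at all times, and define

$$F=G_\ell*(\theta\hat R).$$

**Lemma 4.2.** *In $N$,*

$$|F|+|\nabla F|+|\nabla^2F-\Delta F\,\xi\otimes\xi|\lesssim h,\qquad|\Delta F|\lesssim1.\tag{4.2}$$

*Moreover,*

$$\|F\|_{H^1}^2+\|\Delta F-R\|^2\lesssim E_\Gamma+\ell,\tag{4.3}$$

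$$\|D_tF\|^2+\|D_t\nabla F\|^2\lesssim E_\Gamma+\|u-v\|^2+\ell+\ell\mathcal D.\tag{4.4}$$

*Proof.* Let $S=\theta R$ and $F_0=G_\ell*S$. Then $\|F-F_0\|_{C^2}\lesssim\ell^{-3/2}\|r\|\lesssim\ell$. It therefore suffices to prove (4.2) for $F_0$.

The function $S$ is bounded in $L^\infty\cap BV(\mathbb R^d)$. The singular part of $\nabla S$ is $-\sigma n\,\mathcal H^{d-1}|_{\Gamma_t}$, which is annihilated by $\mathrm{Id}-\xi\otimes\xi$. Since $\nabla\psi(c)=bY+b^2\xi$, it follows that $(\mathrm{Id}-\xi\otimes\xi)\nabla S$ is a function of size $O(f)$. Summing over repeated indices, we obtain

$$\partial_kS=\xi_k\xi_l\partial_lS+O(f),\qquad\xi_l\partial_iS=\xi_i\partial_lS+O(f).$$

Write $\equiv$ for equality of distributions up to the divergence of a field of size $O(f)$. Using also $S=O(f)$,

$$\partial_i\partial_kS\equiv\partial_i(\xi_k\xi_l\partial_lS)\equiv\partial_i\partial_l(\xi_k\xi_lS)\equiv\partial_l(\xi_k\xi_l\partial_iS)\equiv\partial_l(\xi_k\xi_i\partial_lS)\equiv\Delta(\xi_i\xi_kS).$$

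Convolving with $G_\ell$ and using (4.1) gives

$$\partial_i\partial_kF_0=\phi_\ell*(\xi_i\xi_kS)+O(K*f)=\xi_i\xi_k\,\Delta F_0+O(K*f).$$

Also $|F_0|+|\nabla F_0|\lesssim K*f$. On the other hand, boundedness of $S$ gives $\|F_0\|_{C^2}\lesssim\Lambda$ and $|\Delta F_0|\lesssim1$. This proves (4.2).

The bound on $\|F\|_{H^1}$ follows from (4.1) and Lemma 4.1. The rest of (4.3) follows from

$$\|\phi_\ell*S-S\|^2\lesssim\ell\,\|S\|_{L^\infty}\|S\|_{BV}\lesssim\ell,\qquad\|S-R\|^2\lesssim E_\Gamma .$$

For (4.4), put $Q=c(u-v)+J$. The equations for $c$ and $\chi$ give

$$H:=\partial_t(\theta\hat R)+\operatorname{div}(v\,\theta\hat R)=\tfrac\sigma2\big(-\operatorname{div}(\theta Q)+\nabla\theta\cdot Q\big)+\hat R\,v\cdot\nabla\theta .$$

For a multi-index $a$ with $|a|\le1$,

$$D_t\partial^aF(x)=\int(v(x)-v(y))\cdot\nabla\partial^aG_\ell(x-y)\,(\theta\hat R)(y)\,dy+(\partial^aG_\ell*H)(x).$$

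Since $v$ is Lipschitz, the integral is $O(K*|\hat R|)$, and Lemma 4.1 applies.

It remains to treat $H$. Since $\nabla\theta=0$ in $N$, we have $\|\hat R\nabla\theta\|^2\lesssim E_\Gamma+\varepsilon$. Let $c^\flat$ be the truncation of $c$ to $[-1,1]$, and split

$$Q=c^\flat(u-v)+\big((c-c^\flat)(u-v)+J\big).$$

The first part has $L^2$ norm at most $\|u-v\|$. By (2.3) and (2.6), the second has $L^1$ norm $O(\ell^{5/2}(\|u-v\|+\sqrt{\mathcal D}))$. The mapping properties stated after (4.1) now give (4.4). ∎

### The corrector

On $\Gamma_t$ let $\Pi=\mathrm{Id}-n\otimes n$, and define

$$\tau=2\nu_\pm\Pi(Dv)n,\qquad B=2\big(\Pi(Dv)\Pi-\eta\Pi\big).$$

Neither depends on the side from which the trace is taken. For $\tau$ this is the tangential stress balance in (1.2). For $B$ it holds because only tangential derivatives of $v$ occur.

Extend $\tau$ and $B$ constantly along normals and multiply them by $\zeta(z)$. They are then smooth and supported in $N$, with $\tau\cdot\xi=0$ and $B\xi=0$. With $M=\tau\otimes\xi+\xi\otimes\tau$,

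$$2Dv=\frac M{\nu(\chi)}+B+2\eta\,\mathrm{Id}+O(|\vartheta|),\tag{4.5}$$

since the remainder is smooth in each phase and has zero traces on $\Gamma_t$.

Put $\lambda=(\nu_+^{-1}-\nu_-^{-1})/\sigma$, and define

$$w_i=\lambda\,\partial_k\big((\tau_i\xi_k-\xi_i\tau_k)F\big),\qquad\tilde v=v+w .$$

The field $w$ is supported in $N$, and it is solenoidal by antisymmetry. By (1.3), $F\in H^1(0,T;C^2(\overline\Omega))$. Hence $\tilde v$ is admissible in (1.4), and $|\tilde v|^2$ is admissible in (1.3).

**Proposition 4.3.** *The corrector satisfies*

$$|\nabla w|\lesssim\Lambda,\qquad\int\big(|w|+|(\nabla w)^T\xi|\big)f\lesssim\Lambda(E_\Gamma+\ell),\tag{4.6}$$

$$\|w\|^2\lesssim E_\Gamma+\ell,\qquad\|\nabla w\|^2\lesssim\|R\|^2+\Lambda(E_\Gamma+\ell),\tag{4.7}$$

$$\|D_tw\|^2\lesssim E_\Gamma+\|u-v\|^2+\ell+\ell\mathcal D.\tag{4.8}$$

*The stress defect $\Sigma=2\nu(c)D\tilde v-2\nu(\chi)Dv$ satisfies, for every solenoidal $U\in H^1_0$,*

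$$\Big|\int\Sigma:\nabla U\Big|\lesssim\big(\Lambda(E_\Gamma+\ell)\big)^{1/2}\|\nabla U\|.\tag{4.9}$$

*Proof.* By (4.2) and $\tau\cdot\xi=0$,

$$w=O(h),\qquad\nabla w=\lambda|\xi|^2\Delta F\,\tau\otimes\xi+O(h),\qquad(\nabla w)^T\xi=O(h).$$

Also, $w$ is a linear combination of $F$ and $\nabla F$ with smooth coefficients. So (4.6)–(4.8) follow from Lemmas 4.1 and 4.2.

For (4.9), write $\approx$ for equality up to a term whose squared $L^2$ norm is $O(\Lambda(E_\Gamma+\ell))$. We have $h\approx0$, $\vartheta R\approx0$ and $\Delta F\approx R$. Hence $2Dw\approx\lambda RM$. With $\lambda'=(\nu_+-\nu_-)/\sigma$, (2.4) gives

$$\frac1{\nu(c)}-\frac1{\nu(\chi)}\approx\lambda R,\qquad\nu(c)-\nu(\chi)\approx\lambda'R .$$

By (4.5),

$$\Sigma=\nu(c)\Big[2Dw-\Big(\frac1{\nu(c)}-\frac1{\nu(\chi)}\Big)M\Big]+(\nu(c)-\nu(\chi))\big(B+2\eta\,\mathrm{Id}+O(|\vartheta|)\big).$$

Consequently $\Sigma\approx\lambda'\Delta F\,(B+2\eta\,\mathrm{Id})$.

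The multiple of the identity contributes nothing, because $\operatorname{div}U=0$. For the remaining term, two integrations by parts give

$$\int\Delta F\,B_{il}\,\partial_lU_i=\int B_{il}\,\partial_l\partial_kF\,\partial_kU_i+O\big(\|\nabla F\|\,\|\nabla U\|\big).$$

Since $B\xi=0$, (4.2) gives $B\nabla^2F=O(h)$. This proves (4.9). ∎

## 5. Proof of Theorem 1

Put $U=u-\tilde v$, and define

$$\hat E=\int\frac{\rho(c)}2|U|^2+E_\Gamma+\int(\kappa-\vartheta)\,r .$$

By (4.7) and $\|r\|\lesssim\ell$,

$$E\le C(\hat E+C\ell),\qquad\hat E\le C(E+\ell).\tag{5.1}$$

Since $|\vartheta R|=-\vartheta R$, we can also write

$$\hat E=\Big(\mathcal E-\int\rho(c)u\cdot\tilde v+\int\frac{\rho(c)}2|\tilde v|^2\Big)+\int(\kappa-\vartheta)\,\hat c+\int\vartheta\,\psi(\chi).\tag{5.2}$$

The nonlinear function $\psi(c)$ does not appear in (5.2).

**Step 1: evolution of $\hat E$.** The differential relations below are understood as integrated from $0$ to a.e. $t$.

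Use (1.5), then (1.4) with $\varphi=\tilde v$, then the equation $\partial_t\rho(c)+\operatorname{div}j=0$ tested with $|\tilde v|^2/2$. The derivative of the bracket in (5.2) is at most

$$-\int2\nu(c)Du:DU-\int U\cdot\big(\rho(c)\partial_t\tilde v+(j\cdot\nabla)\tilde v\big)-\int X\cdot(\nabla\tilde v)X .$$

By (1.3), (2.6), $\|r\|\lesssim\ell$ and $\|u\|^2\lesssim\mathcal D$,

$$\frac d{dt}\int(\kappa-\vartheta)\,\hat c=\int\psi(c)\,(\partial_t+u\cdot\nabla)(\kappa-\vartheta)+O(\ell+\ell\mathcal D).$$

The function $\vartheta$ vanishes on $\Gamma_t$, and $u-v$ is solenoidal and vanishes on $\partial\Omega$. Hence

$$\frac d{dt}\int\vartheta\,\psi(\chi)=\int\psi(\chi)D_t\vartheta=\int\psi(\chi)\,(\partial_t+u\cdot\nabla)\vartheta .$$

Add these three relations and (2.1) with $\varphi=U$. The result is

$$\frac{d\hat E}{dt}+\int2\nu(c)|DU|^2\le I_1+I_2+I_3+I_4+C(\ell+\ell\mathcal D),\tag{5.3}$$

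where

$$
\begin{aligned}
I_1&=-\int\Sigma:\nabla U,\\
I_2&=\int R\,\big(U\cdot\nabla(\kappa-\vartheta)-D_t\vartheta-w\cdot\nabla\vartheta\big),\\
I_3&=-\int U\cdot\Big((\rho(c)-\rho(\chi))D_tv+\rho(c)D_tw+\big((\rho(c)(u-v)+\rho'J)\cdot\nabla\big)\tilde v\Big),\\
I_4&=-\int X\cdot(\nabla\tilde v)X+\int\psi(c)\,(\partial_t\kappa+\tilde v\cdot\nabla\kappa).
\end{aligned}
$$

Put $Z=\Lambda(E+\ell+\ell\mathcal D)$. We show that each term satisfies

$$|I_i|\lesssim Z+\sqrt Z\,\|\nabla U\|.\tag{5.4}$$

**Step 2: the viscous and bulk terms.** For $I_1$, this is (4.9). For $I_2$, it follows from (2.5), Lemma 2.1 and (4.6).

**Step 3: the inertial term.** If $\rho\equiv0$, then $I_3=0$. Otherwise $\|u-v\|^2+\|U\|^2\lesssim E+\ell$. By (2.4), (2.5), (4.6) and (4.8),

$$|I_3|\lesssim(E+\ell)^{1/2}\|\nabla U\|+(E+\ell+\ell\mathcal D)+\Lambda(E+\ell)+\Lambda\|J\|_{L^{4/3}}\|U\|_{L^4}.$$

By (2.6) and the Sobolev inequality, the last term is $O(\ell\sqrt{\mathcal D}\,\|\nabla U\|)$.

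**Step 4: the capillary term.** Since $\operatorname{div}\tilde v=0$,

$$\tilde v\cdot\nabla\kappa=\operatorname{div}\big((\tilde v\cdot\nabla)\xi-(\xi\cdot\nabla)\tilde v\big)\tag{5.5}$$

in the sense of distributions. Put $\Xi=D_t\xi+(w\cdot\nabla)\xi$. Integrate by parts, and use $\nabla\psi(c)=bX$ and $X=Y+b\xi$:

$$
\begin{aligned}
I_4&=-\int\big(X\cdot(\nabla\tilde v)Y+bX\cdot\Xi\big)\\
&=-\int\Big(Y\cdot(\nabla\tilde v)Y+bY\cdot\big((\nabla\tilde v)^T\xi+\Xi\big)+b^2\,\xi\cdot\Xi\Big).
\end{aligned}
$$

Lemma 2.1 and $\nabla|\xi|^2=O(|\vartheta|)$ give

$$(\nabla\tilde v)^T\xi+\Xi=\eta\xi+O\big(|\vartheta|+|w|+|(\nabla w)^T\xi|\big),\qquad\xi\cdot\Xi=O(\vartheta^2+|\vartheta||w|).$$

By (2.2) and (4.6), therefore,

$$I_4=-\int\eta\,\mathfrak d+O\big(\Lambda(E_\Gamma+\ell)\big).$$

Proposition 3.1 completes the proof of (5.4).

**Step 5: conclusion.** Insert (5.4) into (5.3), and absorb $\|\nabla U\|$ using the inequalities of Korn and Young. Then use (5.1), $E(0)\le\ell$ and $\int_0^T\mathcal D\lesssim1$. For every $\ell\in[\omega^{1/5},\frac13]$ and a.e. $t$, we obtain

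$$E(t)+\int_0^t\|\nabla U\|^2\le C_1\log\frac1\ell\,\Big(\ell+\int_0^tE\Big),\tag{5.6}$$

with $C_1$ independent of $\ell$. The function $E$ does not depend on $\ell$, and the right side is continuous in $\ell$. So the bound for $E(t)$ holds for all these $\ell$ outside a single null set of times.

Let

$$y(t)=\omega^{1/5}+\int_0^tE,\qquad\ell_*=\omega^{\exp(-2C_1T)/5}.$$

If $\ell_*\ge\frac13$, then $\omega$ is bounded below and (1.6) follows from (2.3). Assume $\ell_*<\frac13$. As long as $y\le\frac13$, choosing $\ell=y(t)$ in (5.6) gives

$$y'\le2C_1\,y\log(1/y).$$

Integration yields $y(t)\le\omega^{\exp(-2C_1t)/5}\le\ell_*$. By continuity this holds on all of $[0,T]$.

Now take $\ell=\ell_*$ in (5.6). Its left side is then $O(\ell_*^{1/2})$. By (2.5), $\|R\|^2\lesssim\|R\|_{L^1}\lesssim\sqrt E$. Hence (2.4) and (4.7) give

$$\|c-\chi\|^2+\|\nabla w\|^2\lesssim\ell_*^{1/4}.$$

Since $u-v=U+w$, (1.6) follows with $\gamma=\exp(-2C_1T)/20$. ∎

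## 6. Proof of Theorem 2

Theorem 1 shows that (1) implies (2), and (2) clearly implies (3). Assume (3).

**Step 1: no energy is lost in the limit.** By (2.3), $|c|\to1$ in $L^2(\Omega\times(0,T))$. Together with weak convergence, this gives $c\to\chi$ strongly in that space. Hence

$$\sqrt{\rho(c)}\,u\rightharpoonup\sqrt{\rho(\chi)}\,v,\qquad\sqrt{\nu(c)}\,Du\rightharpoonup\sqrt{\nu(\chi)}\,Dv$$

weakly in space-time $L^2$. Also $\int\xi\cdot\nabla\psi(c)=-\int\kappa\psi(c)\to\sigma|\Gamma_t|$ in $L^1(0,T)$.

Integrating (1.5) over $(0,T)$ gives

$$\int_0^T\!\!\int\Big(\frac{\rho(c)}2|u|^2+\xi\cdot\nabla\psi(c)+e_\xi+(T-t)\big(2\nu(c)|Du|^2+m|\nabla\mu|^2\big)\Big)\le T\mathcal E(0).$$

Let $\mathcal E_*=\int\frac12\rho(\chi)|v|^2+\sigma|\Gamma_t|$ be the classical energy. By (2.1) with $\varphi=v$,

$$\int_0^T\mathcal E_*+\int_0^T\!\!\int(T-t)\,2\nu(\chi)|Dv|^2=T\mathcal E_*(0).$$

The assumption $E(0)\to0$ implies $\mathcal E(0)\to\mathcal E_*(0)$. Comparing the last two displays by weak lower semicontinuity, we find

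$$\int_0^T\!\!\int e_\xi\to0,\qquad m\int_0^{T'}\|\nabla\mu\|^2\to0\quad\text{for every }T'<T.\tag{6.1}$$

By (2.2),

$$b^2=\xi\cdot\nabla\psi(c)+O(\sqrt{e\,e_\xi}),\qquad X\otimes X=b^2\,\xi\otimes\xi+O(\sqrt{e\,e_\xi}).\tag{6.2}$$

By (6.1), both remainders tend to zero in space-time $L^1$.

Suppose that (1) fails. Along a subsequence, either $m\le C\varepsilon^3$ or $m\ge m_0>0$. We show that in both cases $|\Gamma_t|$ is constant, contrary to the hypothesis.

**Step 2: the case $m\le C\varepsilon^3$.** Fix a nonzero $\beta\in C_c^\infty(-1,1)$ with $\beta\ge0$. Put

$$A(t)=\frac1\varepsilon\int\beta(c),\qquad\Theta(s)=\int_{-1}^s\frac\beta q .$$

We have $A=\int(\beta/q^2)(c)\,b^2$. So (6.2) gives

$$A=-\int\kappa\,\Theta(c)+o(1)\longrightarrow\Theta(1)\,|\Gamma_t|\qquad\text{in }L^1(0,T).$$

On the other hand, $c\in L^2_tH^1$ and $\partial_tc\in L^2_t(H^1)'$, so the chain rule applies to $A$. The convective term vanishes, and

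$$|A'|=\frac m\varepsilon\Big|\int\beta''(c)\,\nabla c\cdot\nabla\mu\Big|\lesssim\Big(\frac m{\varepsilon^3}\Big)^{1/2}\sqrt m\,\|\nabla\mu\| .$$

By (6.1), this tends to zero in $L^2(0,T')$ for every $T'<T$. As $\Theta(1)>0$, the area is constant.

**Step 3: the case $m\ge m_0$.** Now (6.1) gives $\nabla\mu\to0$ in $L^2(\Omega\times(0,T'))$. Testing the equation for $\mu$ with $v\cdot\nabla c$, we get

$$\int X\otimes X:\nabla v=\int\mu\,v\cdot\nabla c=-\int c\,v\cdot\nabla\mu\longrightarrow0\qquad\text{in }L^1(0,T').$$

By (6.2), the left side equals $-\int\operatorname{div}(\eta\xi)\,\psi(c)+o(1)$. This converges to

$$\sigma\int_{\Gamma_t}\eta=-\sigma\frac d{dt}|\Gamma_t| .$$

Again the area is constant. ∎

## 7. Proof of Theorem 3

Divide the momentum equation of [2, 16] by its tension coefficient. The forces $-c\nabla\mu$ and $-\varepsilon\operatorname{div}(\nabla c\otimes\nabla c)$ differ by a gradient. The system is therefore (1.1) with $\rho\equiv0$, constant $\nu$, and covariant derivatives. Weak and classical solutions are defined as before, with velocities and vector test functions orthogonal to the Killing fields.

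Let $z$ be the signed geodesic distance to $\Gamma_t$, and let the fibres in Lemma 2.2 be normal geodesics. Take $w=0$. Then $\Sigma=0$ and $I_3=0$, and Section 4 is not needed.

The computations in Sections 2, 3, 5 and 6 use the chain rule, the divergence theorem, symmetry of the Hessian of a scalar function, and (5.5). The first three hold on any Riemannian manifold. So does (5.5), which is the identity

$$\operatorname{div}[v,\xi]=v\cdot\nabla\operatorname{div}\xi-\xi\cdot\nabla\operatorname{div}v$$

for the Lie bracket.

The only vector test functions used are $v$ and $U=u-v$, and both are orthogonal to the Killing fields. For such fields the surface Korn inequality $\|U\|_{H^1}\le C\|DU\|$ holds (see [18] and [16, §3]). It replaces the Korn and Poincaré inequalities on $H^1_0$. The proofs are otherwise unchanged. ∎

## References

1. H. Abels, H. Garcke, G. Grün, Thermodynamically consistent, frame indifferent diffuse interface models for incompressible two-phase flows with different densities, *Math. Models Methods Appl. Sci.* 22 (2012), 1150013.
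2. M. Olshanskii, M. Shakipov, Analysis of TraceFEM for the surface Stokes–Cahn–Hilliard model, arXiv preprint, November 2026.
3. D. Jacqmin, Calculation of two-phase Navier–Stokes flows using phase-field modeling, *J. Comput. Phys.* 155 (1999), 96–127.
4. F. Magaletti, F. Picano, M. Chinappi, L. Marino, C. M. Casciola, The sharp-interface limit of the Cahn–Hilliard/Navier–Stokes model for binary fluids, *J. Fluid Mech.* 714 (2013), 95–126.
5. T. H. B. Demont, S. K. F. Stoter, E. H. van Brummelen, Numerical investigation of the sharp-interface limit of the Navier–Stokes–Cahn–Hilliard equations, *J. Fluid Mech.* (2023); arXiv:2301.01665.
6. H. Abels, D. Lengeler, On sharp interface limits for diffuse interface models for two-phase flows, *Interfaces Free Bound.* 16 (2014), 395–418.
7. H. Abels, A. Marquardt, Sharp interface limit of a Stokes/Cahn–Hilliard system, Parts I and II, arXiv:2003.03139 and arXiv:2003.14267.
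8. H. Abels, J. Fischer, M. Moser, Approximation of classical two-phase flows of viscous incompressible fluids by a Navier–Stokes/Allen–Cahn system, *Arch. Ration. Mech. Anal.* (2024); arXiv:2311.02997.
9. H. Abels, M. Fei, M. Moser, Sharp interface limit for a Navier–Stokes/Allen–Cahn system in the case of a vanishing mobility, arXiv:2304.12096.
10. H. Abels, M. Fei, Y. Liu, M. Moser, Higher order convergence for the sharp interface limit of 3D Navier–Stokes/Allen–Cahn systems, arXiv:2606.30532.
11. F. Boyer, Mathematical study of multi-phase flow under shear through order parameter formulation, *Asymptot. Anal.* 20 (1999), 175–212.
12. H. Abels, D. Depner, H. Garcke, Existence of weak solutions for a diffuse interface model for two-phase flows of incompressible fluids with different densities, *J. Math. Fluid Mech.* 15 (2013), 453–480.
13. M. Köhne, J. Prüss, M. Wilke, Qualitative behaviour of solutions for the two-phase Navier–Stokes equations with surface tension, *Math. Ann.* 356 (2013), 737–792.
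14. J. Fischer, T. Laux, T. M. Simon, Convergence rates of the Allen–Cahn equation to mean curvature flow: a short proof based on relative entropies, *SIAM J. Math. Anal.* 52 (2020), 6222–6233.
15. S. Hensel, Y. Liu, The sharp interface limit of a Navier–Stokes/Allen–Cahn system with constant mobility: convergence rates by a relative energy approach, arXiv:2201.09423.
16. M. Olshanskii, M. Shakipov, Surface Stokes–Cahn–Hilliard system: analysis and structure-preserving discretization, arXiv:2610.06552.
17. J. Fischer, S. Hensel, Weak–strong uniqueness for the Navier–Stokes equation for two fluids with surface tension, *Arch. Ration. Mech. Anal.* 236 (2020), 967–1087.
18. T. Jankuhn, M. A. Olshanskii, A. Reusken, Incompressible fluid problems on embedded surfaces: modeling and variational formulations, *Interfaces Free Bound.* 20 (2018), 353–377.
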